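\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
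\title[Anderson--Bernoulli localization in high dimension]{Localization up to the effective band edges for the lattice Anderson--Bernoulli model in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Liu and Zhang proved that the Anderson--Bernoulli model on $\Z^d$ is localized in an unquantified neighborhood of the bottom of its spectrum. For large $d$ and every disorder strength $\lambda$, we extend localization up to the energy $d+\lambda/2-\sqrt{d^2+\lambda^2/4}+O(1)$. When $\lambda$ is at least of order $d$, we prove localization on the whole spectrum outside two intervals of length $2d+O(1)$. For $\lambda$ comparable to $d$ and at most $4d$, this includes a window of width of order $d$ at the center of the spectrum. The thresholds are sharp in the following sense: localization holds up to an exponentially small distance from them, and immediately past them eigenfunction correlations extend over distances exponentially large in $d$. The proof combines an exponentially accurate effective-medium approximation with a localization criterion that is explicit in $d$ and uniform for large $\lambda$.
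\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result and background}
The \emph{Anderson--Bernoulli model (ABM)} describes an electron in a random binary alloy. It is the operator
\[
 H=-\Delta+\lambda V=2d-A+\lambda V\quad\text{on }\ell^2(\Z^d),\qquad \lambda>0,
\]
where $A$ is the adjacency operator of $\Z^d$ and the $V_x$ are independent and uniform on $\{0,1\}$. Its spectrum is almost surely $\Sigma=[0,4d]\cup[\lambda,\lambda+4d]$ \cite{Kir08}. Li, Liu and Zhang \cite{LLZ26} recently proved localization in an interval $[0,E_*(d,\lambda)]$ in every dimension. Their $E_*$ is a small unspecified constant. This paper asks how far localization extends.

We write $|x|$ for the maximum norm and $Q_r(x)=\{y\in\Z^d:|y-x|\le r\}$, with $Q_r=Q_r(0)$. For an open interval $I$, the \emph{eigenfunction correlator} is
\[
 \mcQ_I(x,y)=\sup\bigl\{|\langle\delta_x,f(H)\delta_y\rangle|:f\in C_c(I),\ |f|\le1\bigr\}\le1 .
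\]
We say that $H$ is \emph{localized in $I$ with length $\xi$} if two properties hold. First, almost surely the spectrum in $I$ is pure point, and each eigenfunction $\psi$ with eigenvalue in $I$ satisfies $\limsup_{|y|\to\infty}|y|^{-1}\log|\psi(y)|\le-1/\xi$. Second, for all large $|y|$,
\begin{equation}\label{eq:loc}
 \P\bigl[\mcQ_I(0,y)>e^{-|y|/\xi}\bigr]\le\exp(-|y|^{1/4}).
\end{equation}
Since $\mcQ_I$ is the total variation on $I$ of a spectral measure, \eqref{eq:loc} and Minkowski's inequality give
\[
 \E\sup_{t\in\R}\bigl\|(1+|x|)^b e^{-itH}\one_I(H)\delta_0\bigr\|^q<\infty\qquad\text{for all }b,q>0 .
\]
In \cite{LLZ26} this moment bound is obtained for $q$ below a threshold depending on $b$.

To state the main result, put
\[
 E_\infty=d+\frac\lambda2-\sqrt{d^2+\frac{\lambda^2}4},\qquad
 \mcB_\infty=[E_\infty,\,E_\infty+2d]\cup[2d+\lambda-E_\infty,\,4d+\lambda-E_\infty].
\]
We call the two intervals of $\mcB_\infty$ the \emph{effective bands}. They contain the two diagonal values $2d$ and $2d+\lambda$ of $H$. Given $\eps>0$, let $\mcN$ be the closed $\eps d$-neighborhood of $\{2d,2d+\lambda\}$.

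\begin{theorem}\label{thm:main}
For every $0<\eps\le1/2$ there are $c,C,d_0>0$, depending only on $\eps$, such that the following holds for all $d\ge d_0$ and all $\lambda>0$. There is a compact set $\mcB\supset\mcN$, which is a union of at most two intervals and lies within Hausdorff distance $C$ of $\mcB_\infty\cup\mcN$, with these properties.
\begin{enumerate}
\item[(a)] Let $e^{-cd}\le\eta\le1$, and let $I$ be an open interval with $\dist(I,\mcB)\ge\eta$. Then $H$ is localized in $I$ with length $(d/\eta)^C$. If in addition $\lambda\le e^d$, then $\sum_{y}\E\mcQ_I(0,y)\le e^{-d}$.
\item[(b)] For every open interval $J\subset\mcB\setminus\mcN$ of length at least $e^{-cd}$,
\[
 \sum_{|y|>e^{cd}}\E\mcQ_J(0,y)\ge c .
\]
\end{enumerate}
\end{theorem}

The same method gives an explicit interval in every dimension.

\begin{theorem}\label{thm:alld}
For every $0<\eps\le1/2$ there is $c=c(\eps)>0$ such that, for all $d\ge1$ and $\lambda>0$, the operator $H$ is localized, with some finite length, in $\bigl(-\infty,\frac{1-\eps}2\min(\lambda,cd)\bigr)$.
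\end{theorem}

We comment on these statements. First, Theorem~\ref{thm:alld} contains the main theorem of \cite{LLZ26}, with $E_*$ an absolute multiple of $\min(\lambda,d)$. Since $E_\infty\le\lambda/2$, the two theorems together give $E_*=(1-o(1))E_\infty$ as $d\to\infty$, uniformly in $\lambda>0$. Note that $E_\infty\to d$ as $\lambda\to\infty$.

Second, suppose that $\lambda/d$ is bounded below, and choose $\eps$ with $\eps d\le E_\infty/2$. Then $\mcN$ lies well inside $\mcB_\infty$, and $\mcB$ consists of two intervals whose four endpoints are within $O(1)$ of those of $\mcB_\infty$. Part (a) gives localization on a subset of $\Sigma$ of measure $\min(\lambda,4d)-O(1)$, which is asymptotically half of the spectrum when $\lambda\ge4d$. For $\lambda=2d$, say, the spectrum is $[0,6d]$, and the localized set is, up to bounded errors in the endpoints,
\[
 [0,(2-\sqrt2)d]\ \cup\ [(4-\sqrt2)d,(2+\sqrt2)d]\ \cup\ [(4+\sqrt2)d,6d].
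\]
The middle interval surrounds the center of the spectrum and is far from both spectral edges.

Third, for $\lambda\le e^d$ the sum in (b) is exponentially small on one side of each of these endpoints and bounded below on the other, and the change takes place in a window of width $O(e^{-cd})$. We expect the endpoints to be mobility edges up to such an error, but we do not prove this. Part (b) does not exclude localization in $\mcB$ with an extremely large length, and it says nothing about $\mcN$. Also, the energies in (a) fill a large part of $\Sigma$ but carry a very small fraction of the states.

We now place these results among earlier ones.

\smallskip
\noindent\textbf{Localization for the ABM.}
In dimension one the whole spectrum is localized \cite{CKM87}. In higher dimension, the multiscale analysis of Fr\"ohlich and Spencer \cite{FS83} was adapted to Bernoulli variables by Bourgain \cite{Bou04}, and by Bourgain and Kenig \cite{BK05} in the continuum. On the lattice, localization near the edge is due to Ding and Smart \cite{DS20} for $d=2$, to Li and Zhang \cite{LZ22} for $d=3$, and to Li, Liu and Zhang \cite{LLZ26} in general. Li \cite{Li22} treated $d=2$ at large disorder, away from finitely many energies, and Imbrie \cite{Imb21} treated large disorder when the potential takes many values.

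\smallskip
\noindent\textbf{The size of the localized region.}
For regular single-site laws, explicit regions are known at weak disorder \cite{Klo02,Elg09} and at strong disorder \cite{Sch15}. On trees, Bapst \cite{Bap14} found the asymptotics of the localization threshold at large connectivity. Absolutely continuous spectrum on $\Z^d$, $d\ge3$, was recently announced for the uniform law at weak disorder \cite{OAI26}; that regime does not include $\lambda$ of order $d$. The splitting of the band of a binary alloy is a classical prediction of effective-medium theories \cite{VKE68,VV92}, and the rare states that fill the resulting gap go back to Lifshitz \cite{Lif65}. We know of no earlier proof of localization at the center of the spectrum of the ABM in high dimension.

\subsection{Proof strategy}
The effective bands have a simple origin. Apply $H$ to $e^{i\theta\cdot x}F(V_x)$. When $d$ is large, the values of $F$ at the $2d$ neighbors of a site average out, and $H$ acts on $F$ approximately as
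\begin{equation}\label{eq:M}
 M(\alpha)F=(2d+\lambda V_0)F-\alpha\,\E F,\qquad \alpha=\alpha(\theta)=2\sum_{j=1}^d\cos\theta_j .
\end{equation}
This is a $2\times2$ matrix with eigenvalues $2d+\frac12(\lambda-\alpha\pm\sqrt{\lambda^2+\alpha^2})$. They sweep out $\mcB_\infty$ as $\alpha$ runs over $[-2d,2d]$.

\smallskip
\noindent\textbf{An exponentially accurate effective medium.}
To define $\mcB$, we let $F$ depend on the potential in an $\ell^1$-ball whose radius is a small multiple of $d$. This is a truncation of the augmented space of Mookerjee \cite{Moo73}. On such a ball $A$ has norm much smaller than $d$, so the truncation error is exponentially small. For $E\in\mcB\setminus\mcN$ we obtain long-lived plane waves, which prove (b). For $E\notin\mcB$, only the Fourier modes with $|\alpha(\theta)|$ of order $d$ can create spectrum. These modes have exponentially small density, and a matrix concentration inequality shows that they see only the averaged medium. Hence cubes have a spectral gap at $E$ with overwhelming probability.

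\smallskip
\noindent\textbf{A criterion with explicit constants.}
We must deduce localization from this gap at one scale, which is at most exponential in $d$ and does not grow with $\lambda$. The constants in \cite{LLZ26} depend on $d$ and $\lambda$ in an unquantified way, so we prove a different criterion, Theorem~\ref{thm:crit}. To each finite set we attach an integer \emph{charge}, which counts the solutions that decay across its boundary. The charge cannot increase when a defect is enlarged through its good surroundings, and the key lemma shows that it decreases with a probability independent of the size of the defect. The randomness for this comes from a sparse hidden set of flips, a variant of the free sites of \cite{Bou04,BK05}.

Removing resonances one at a time by rank-one perturbations is an idea of Imbrie \cite{Imb21}. For exact eigenfunctions, the identity in Step~4 of Lemma~\ref{lem:discharge} appears in the work of Ganguly and Nachmias \cite{GN26}. Growing clusters until they become neutral resembles the decoder of Bravyi and Haah \cite{BH13}.

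\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:flux} states the criterion and proves the key lemma, and Section~\ref{sec:msa} completes the proof of the criterion. Section~\ref{sec:bands} constructs $\mcB$ and proves Theorems~\ref{thm:main}(a) and~\ref{thm:alld}. Section~\ref{sec:inside} proves Theorem~\ref{thm:main}(b).

\section{The flux form and the discharge lemma}\label{sec:flux}

For $B\subset\Z^d$, write $B^{+r}=\bigcup_{x\in B}Q_r(x)$ and $B^{-r}=\{x:Q_r(x)\subset B\}$, and let $\|f\|_B$ be the norm in $\ell^2(B)$. Functions are complex-valued. The cube $Q_s(x)$ is \emph{$E$-resonant} if $\|(H-E)f\|<s^{-1/2}\|f\|$ for some $f$ supported in it. This depends only on the potential in the cube.

\begin{theorem}\label{thm:crit}
There is an absolute constant $C_0$ with the following property. Let $d\ge1$, $\lambda>0$, let $I$ be an open interval, and let $s\ge(2d/\min(1,\lambda))^{C_0}$ be an integer. Suppose that
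\begin{equation}\label{eq:hyp}
 \P[Q_s\text{ is $E$-resonant}]\le s^{-C_0d^4}\qquad\text{for all }E\in\bar I\cap\Sigma .
\end{equation}
Then $H$ is localized in $I$ with length $100s$, and \eqref{eq:loc} holds as soon as $|y|\ge s^{C_0d^2}\log^{10}(e+\lambda)$. Moreover, $\E\mcQ_I(0,y)\le s^{-C_0d^4/2}$ for every $y$.
\end{theorem}

In this section and the next we assume these hypotheses, and until Section~\ref{ssec:energy} we fix $E\in\bar I\cap\Sigma$. We use without comment elementary inequalities between $d$, $s$ and larger scales. They hold uniformly in $d$ because $s\ge(2d)^{C_0}$ and $C_0$ is large.

We need the cone property (see \cite[Section 2]{LZ22}). If $(H-E)\psi$ vanishes at $y+e_1$, then solving that equation for $\psi(y)$ gives a site $y'$ with
\begin{equation}\label{eq:cone}
 y'_1>y_1,\qquad |y'-y|\le2,\qquad |\psi(y)|\le(4d+\lambda)|\psi(y')| .
\end{equation}
In particular, $(H-E)\psi=0$ has no nonzero finitely supported solution on $\Z^d$.

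\subsection{Good sites}
To keep the estimates uniform for large $\lambda$, we normalize the rows of $H-E$. Put
\[
 D_x=2d+\lambda V_x-E,\qquad w_x=\max(1,|D_x|),\qquad T=w^{-1}(H-E).
\]
Since $E\in\Sigma$, one of the two possible values $w^0,w^1$ of $w_x$ is at most $2d$. Hence
\begin{equation}\label{eq:ww}
 \frac{\lambda}{w^0w^1}\ge\frac{\lambda}{2d(2d+\lambda)}\ge\frac1s .
\end{equation}

\begin{lemma}\label{lem:agmon}
Suppose that $\|(H-E)f\|\ge\frac12s^{-1/2}\|f\|$ for all $f$ supported in $Q_s(x)$. Then every $f:\Z^d\to\mathbb C$ satisfies
\[
 |f(x)|\le4s^{0.6}\|Tf\|_{Q_s(x)}+\exp(-s^{1/3})\|f\|_{Q_s(x)} .
\]
\end{lemma}

\begin{proof}
First let $f$ be supported in $Q_{s-1}(x)$. Set $h=\operatorname{sgn}(D)Tf$ where $|D|>1$, and $h=0$ elsewhere. Then $f-h$ is supported in $Q_s(x)$, and $(H-E)(f-h)=\one_{|D|\le1}Tf+Ah$. The hypothesis gives $\|f\|\le\|h\|+\|f-h\|\le s^{0.6}\|Tf\|$.

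For general $f$, apply this to $\chi f$, where $\chi(y)=(e^{-\kappa|y-x|}-e^{-\kappa s})_+$ and $\kappa=s^{-0.6}/(8d)$. For neighbors $y,y'$ we have $|\chi(y)-\chi(y')|\le2\kappa(\chi(y')+e^{-\kappa s})\one_{Q_s(x)}(y')$. Commuting $\chi$ with $T$ therefore gives
\[
 \|\chi f\|\le s^{0.6}\|Tf\|_{Q_s(x)}+\tfrac12\bigl(\|\chi f\|+e^{-\kappa s}\|f\|_{Q_s(x)}\bigr).
\]
Since $\chi(x)\ge1/2$ and $\kappa s\ge s^{1/3}+1$, the lemma follows.
\end{proof}

We next set aside a little randomness. Let $\ell=(d+1)(2s+1)\le s^2$. For $0\le j\le d$, delete from $\Z$ the integers whose residue modulo $\ell$ lies in $[j(2s+1),(j+1)(2s+1))$, and call a product of $d$ of the remaining intervals a \emph{$j$-cube}. Each integer is deleted for exactly one $j$, so each site lies in a $j$-cube for some $j$. Assign it to the one with least $j$. The sites assigned to one cube form a \emph{patch}. The patches partition $\Z^d$, have diameter less than $\ell$, and have fewer than $s^{2d}$ sites. Each $Q_s(x)$ meets at most one $j$-cube for each $j$, and hence at most $d+1$ patches.

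Let $\bar V$ have the law of $V$. A configuration is \emph{admissible} if it differs from $\bar V$ in at most one site of each patch. We realize $V$ by choosing, independently in each patch $P$, one of the $|P|+1$ admissible values uniformly at random. This gives $V$ the correct law.

Call $x$ \emph{good} if $Q_s(x)$ is not $E$-resonant for any admissible configuration. This depends only on $\bar V$ in $Q_s(x)$. Flipping a fixed set of sites preserves the law of $\bar V$, so \eqref{eq:hyp} gives
\begin{equation}\label{eq:bad}
 \P[x\text{ is not good}]\le(|Q_s|+1)^{d+1}s^{-C_0d^4}\le s^{-C_0d^4/2}.
\end{equation}

\subsection{Charge and neutral sets}
For a site $x$ and a finite set $B$, define the Hermitian forms
\[
 \phi_x(f)=|f(x)|^2-|Q_s|^{-1}\|f\|^2_{Q_s(x)},\qquad \Phi_B(f)=\sum_{x\in B}\phi_x(f).
\]
By Lemma~\ref{lem:agmon}, for every admissible $V$ and every good $x$,
\begin{equation}\label{eq:good}
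 \phi_x(f)\le-|f(x)|^2+s^2\|Tf\|^2_{Q_s(x)} .
\end{equation}
The form $\Phi_B$ is a flux through the boundary of $B$. Indeed, it equals $|Q_s|^{-1}\sum(|f(x)|^2-|f(y)|^2)$, summed over $x\in B$ and $y\notin B$ with $|x-y|\le s$. Therefore
\begin{equation}\label{eq:bdry}
 -\|f\|^2_{B^{+s}\setminus B}\le\Phi_B(f)\le\|f\|^2_{B\setminus B^{-s}} .
\end{equation}

\begin{definition}
Let $\Sol(B)$ be the space of functions with $(H-E)f=0$ on $B^{+s}$. The \emph{charge} $\ch(B)$ is the largest dimension of a subspace of $\Sol(B)$ on which $\Phi_B$ is positive definite. The \emph{core} of a finite set $S$ is $S^\circ=S^{-5\ell}$. We call $S$ \emph{neutral} if $\ch(S^\circ)=0$ and all sites of $S\setminus S^\circ$ are good.
\end{definition}

The charge of $B$ depends only on $V$ in $B^{+s}$. By \eqref{eq:bdry}, $\ch(B)\le|B|$. A single site has empty core, so it is neutral exactly when it is good.

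Suppose that $B\subset B'$, and that $B'\setminus B$ is the disjoint union of a set $G$ of good sites and of some sets of charge zero. Then \eqref{eq:good} gives
\begin{equation}\label{eq:mono}
 \Phi_{B'}(f)\le\Phi_B(f)-\|f\|_G^2\quad\text{for }f\in\Sol(B'),\qquad\text{and so}\qquad\ch(B')\le\ch(B).
\end{equation}

\subsection{The discharge lemma}
Fix $\bar V$, an admissible $V$, an integer $L\ge s^{20d}$, and a partition of $\Z^d$ into \emph{tiles} of diameter at most $L$. For a finite union of tiles $X$, let $X[t]$ be the union of the tiles that meet $X^{+t}$. Take $t\ge L$, put
\[
 S=X[t],\qquad S'=X[t+L^3],
\]
and assume that $|S'|\le\exp(\sqrt L)$ and that all tiles in $S'\setminus X$ are neutral.

Let $K$ be the union of $S^\circ$ and the cores of the tiles in $S'\setminus S$. The set $S^\circ$ contains $X$ and the cores of all tiles in $S$. Thus all sites of $S'\setminus K$ are good, $K\subset(S')^\circ$, and $\ch((S')^\circ)\le\ch(S^\circ)$ by \eqref{eq:mono}. Let $U$ be the union of the patches contained in $S'$, and let $O$ be the union of those among them that do not meet $K^{+s}$. Then
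\begin{equation}\label{eq:geom}
 K^{+s}\subset U\setminus O\subset K^{+2\ell},\qquad K^{+4\ell}\subset(S')^{-\ell}\subset U .
\end{equation}
Changing $V$ admissibly on $O$ affects neither $\ch(S^\circ)$ nor the neutrality of these tiles.

\begin{lemma}\label{lem:discharge}
Suppose that $q=\ch(S^\circ)\ge1$. If $V|_O$ is resampled uniformly among its admissible values, then $\ch((S')^\circ)<q$ with probability at least $s^{-20d}$.
\end{lemma}

\begin{proof}
All configurations in this proof are admissible and agree outside $O$. Call one \emph{persistent} if $\ch((S')^\circ)=q$. We may assume that a persistent configuration exists. Let $\partial=U\setminus U^{-1}$, a subset of $O$. For $f$ supported in $U$, put
\[
 Y_Vf=\one_U(H-E)f+i\one_\partial f,\qquad \hat T_V=w^{-1}Y_V,\qquad
 \mcW=\{f\in\ell^2(U):Y_Vf=0\text{ on }U\setminus O\}.
\]
The space $\mcW$ does not depend on $V|_O$, and $\hat T_V$ maps it into $\ell^2(O)$. The equations defining $\mcW$ are linearly independent, because a relation among them would be a finitely supported solution. Hence $\dim\mcW=|O|$.

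\smallskip
\noindent\textbf{Step 1: persistence gives approximate solutions.}
Put $\tau=e^{-L/4}$. We claim that for persistent $V$ there is a $q$-dimensional space $\mathcal U_V\subset\mcW$ whose nonzero elements $\psi$ vanish on $\partial$, do not vanish identically on $O$, and satisfy
\begin{equation}\label{eq:approx}
 \operatorname{supp}(H-E)\psi\subset O,\qquad\|(H-E)\psi\|\le\tau\|\psi\|_O .
\end{equation}

Take a $q$-dimensional subspace of $\Sol((S')^\circ)$ on which $\Phi_{(S')^\circ}$ is positive definite, and a nonzero $f$ in it. For $0\le j\le L+1$ let $S_j=X[t+2Lj]$ and $F_j=\Phi_{S_j}(f)$. Then $S_j^{+L}\subset S_{j+1}$ and $S_{L+1}\subset(S')^\circ$, so $F_j>0$ by \eqref{eq:mono}. Sites within distance $s$ of both $S_j$ and its complement lie outside $K^{+2\ell}$, hence in $O$. By \eqref{eq:mono} and \eqref{eq:bdry},
\[
 F_{j-1}\ge F_j+\|f\|^2_{(S_j\setminus S_{j-1})\setminus K}\ge2F_j .
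\]
Let $\psi=\one_{S_L}f$. By \eqref{eq:bdry}, $0<F_0\le\|\psi\|_O^2$. The function $(H-E)\psi$ is supported in $\Gamma=S_L^{+1}\setminus S_L^{-1}\subset O$ and has norm at most $2d\|f\|_\Gamma$. Finally $\|f\|_\Gamma^2\le F_{L-1}-F_{L+1}\le2^{1-L}F_0$. This proves the claim.

\smallskip
\noindent\textbf{Step 2: a fixed subspace on which all the $\hat T_V$ are bounded below.}
Since $\mcW\subset\Sol(S^\circ)$, we can choose a subspace $\mcW_-\subset\mcW$ of codimension exactly $q$ on which $\Phi_{S^\circ}\le0$. It does not depend on $V|_O$. We claim that for every $V$,
\begin{equation}\label{eq:coercive}
 \|f\|_{U\setminus K}\le s^{6d}\|\hat T_Vf\|,\qquad f\in\mcW_- .
\end{equation}
As $f$ has finite support, $\sum_{x\in\Z^d}\phi_x(f)=0$. We have $\Phi_K(f)\le0$, and $\phi_x(f)\le0$ for $x\notin U$. Applying \eqref{eq:good} on $U\setminus K$ gives
\[
 \|f\|^2_{U\setminus K}\le s^2|Q_s|\,\|Tf\|^2\le s^2|Q_s|\bigl(\|\hat T_Vf\|+(2d+1)\|f\|_\partial\bigr)^2 .
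\]
On the other hand, $\|f\|_\partial^2=\sum_{x\in O}\operatorname{Im}\bigl(\overline{f(x)}\,Y_Vf(x)\bigr)$. Where $|D_x|>1$, substitute $f=(Y_Vf+Af-i\one_\partial f)/D$ for the first factor, and note that $|Y_Vf|^2/D$ is real. In either case the term at $x$ is at most $(|Af(x)|+|f(x)|)\,|\hat T_Vf(x)|$. Thus $\|f\|^2_\partial\le(2d+1)\|f\|_{U\setminus K}\|\hat T_Vf\|$, and \eqref{eq:coercive} follows.

If $f\in\mcW_-$ and $\hat T_Vf=0$, then $f$ is a solution supported in $K$, so $f=0$. Therefore the orthogonal projection $\Pi_V$ of $\ell^2(O)$ onto $(\hat T_V\mcW_-)^\perp$ has rank $q$.

\smallskip
\noindent\textbf{Step 3: weights.}
For $B\subset O$, put $\rho_V(B)=\sum_{u\in B}\|\Pi_V\delta_u\|^2$, so that $\rho_V(O)=q$. Let $b=s^{7d}$ and $\Theta=4b^2$. We claim that
\begin{equation}\label{eq:compare}
 \rho_{V'}(B)\le\Theta\,\rho_V(B)\qquad\text{if $V'=V$ outside $B$.}
\end{equation}
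For $f\in\mcW_-$, the function $(\hat T_{V'}-\hat T_V)f$ is supported in $B$, and its norm is at most $2(2d+2)\|f\|_{U\setminus K}\le b\|\hat T_{V'}f\|$. So each $y$ in the range of $\Pi_V$ satisfies $|\langle y,\hat T_{V'}f\rangle|\le b\|y\|_B\|\hat T_{V'}f\|$, that is, $\|(1-\Pi_{V'})y\|\le b\|y\|_B$. For orthogonal projections of equal finite rank, the Hilbert--Schmidt norm satisfies
\begin{equation}\label{eq:HS}
 \|\Pi-\Pi'\|_{\rm HS}^2=2\|(1-\Pi')\Pi\|_{\rm HS}^2 .
\end{equation}
Summing over an orthonormal basis gives $\|\Pi_V-\Pi_{V'}\|_{\rm HS}\le b\sqrt{2\rho_V(B)}$. Since $\rho_V(B)=\|\one_B\Pi_V\|_{\rm HS}^2$, this proves \eqref{eq:compare}.

\smallskip
\noindent\textbf{Step 4: a change in a heavy patch destroys persistence.}
Call a patch $P\subset O$ \emph{heavy} for $V$ if $\rho_V(P)\ge1/(2|O|)$. We show that $V$ can then be changed inside $P$ to a non-persistent configuration.

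Let $V^0$ agree with $\bar V$ on $P$ and with $V$ elsewhere. By \eqref{eq:compare}, some $u\in P$ has $\rho_{V^0}(\{u\})\ge1/(2\Theta|O|^2)$. Let $V^1$ be $V^0$ flipped at $u$. Both are admissible, and by \eqref{eq:compare} again, $\|\Pi_{V^j}\delta_u\|\ge\beta:=\exp(-2\sqrt L)$ for $j=0,1$.

Suppose that both are persistent, and let $H^j,w^j$ correspond to $V^j$. For $\psi\in\mathcal U_{V^j}$ and $f\in\mcW_-$, \eqref{eq:approx} and \eqref{eq:coercive} give
\[
 |\langle\one_Ow^j\psi,\hat T_{V^j}f\rangle|=|\langle(H^j-E)\psi,f\rangle|\le\tau b\,\|w^j\psi\|_O\|\hat T_{V^j}f\| .
\]
By \eqref{eq:HS}, the projection onto the $q$-dimensional space $\one_Ow^j\mathcal U_{V^j}$ is within $\tau b\sqrt{2q}\le\beta/2$ of $\Pi_{V^j}$. So there is $\psi_j\in\mathcal U_{V^j}$ with $\|w^j\psi_j\|_O=1$ and $w^j_u|\psi_j(u)|\ge\beta/2$. Now \eqref{eq:ww} and \eqref{eq:approx} give
\[
 \frac{\beta^2}{4s}\le\lambda|\psi_0(u)\psi_1(u)|
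 =\bigl|\langle\psi_0,(H^1-E)\psi_1\rangle-\langle(H^0-E)\psi_0,\psi_1\rangle\bigr|\le2\tau,
\]
which is false.

\smallskip
\noindent\textbf{Step 5: counting.}
Let $\mathcal A$ be the set of persistent configurations. For each $V$, the heavy patches carry total weight at least $q-\frac12\ge q/2$. Step 4 assigns to each pair $(V,P)$, with $V\in\mathcal A$ and $P$ heavy, a pair $(V',P)$ with $V'\notin\mathcal A$ and $V'=V$ outside $P$. Each pair $(V',P)$ arises at most $s^{2d}$ times. By \eqref{eq:compare},
\[
 \frac q2\,|\mathcal A|\le\Theta s^{2d}\sum_{V'\notin\mathcal A}\sum_{P\subset O}\rho_{V'}(P)=4s^{16d}q\,|\mathcal A^c| .
\]
The lemma follows.
\end{proof}

\section{Multiscale analysis}\label{sec:msa}

In this section we prove Theorem~\ref{thm:crit}. We first cover $\Z^d$ by tiles that are neutral with high probability, then deduce decay at a fixed energy, and finally treat all energies at once.

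\subsection{The tilings}
Let $\gamma=100d$ and $L_0=s^{20d}$, and take any integers with $L_k^\gamma\le L_{k+1}\le L_k^{\gamma^2}$. Every integer that is at least $L_0^\gamma$ occurs in such a sequence. The tiles of level $0$ are the single sites. A tile that is not neutral is called \emph{active}, and so are its sites.

Suppose that level $k$ is defined, with tiles of diameter at most $L_k$. Write $L=L_k$, $L'=L_{k+1}$ and $R=\sqrt{L'}$. Join two active sites if their distance is at most $3R$, and call the connected components \emph{clusters}. Each cluster is a union of tiles. A cluster $X$ is \emph{isolated} if $X^{+L'/3}$ contains at most $(L')^{1/3}$ active sites. To form level $k+1$, merge the tiles of $X[R]$ into one \emph{new} tile for every isolated cluster $X$, and keep all other tiles.

The new tiles are disjoint, all tiles in $X[R]\setminus X$ are neutral, and
\begin{equation}\label{eq:diam}
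 \operatorname{diam}X[R]\le3R|X|\le3(L')^{5/6}.
\end{equation}
Two further properties follow by induction on $k$.
\begin{enumerate}
\item[(1)] The level-$k$ tile containing $x$, and whether it is active, are determined by $\bar V$ and $V$ in $Q_{L_k}(x)$.
\item[(2)] The tilings of levels at most $k$, and their active tiles, are unchanged if $V$ is changed admissibly outside the sets $(S^\circ)^{+s}$, where $S$ runs over the tiles of level $k$. Indeed, the core of each earlier tile lies in the core of a level-$k$ tile.
\end{enumerate}

\begin{lemma}\label{lem:active}
For $k\ge1$, we have $p_k:=\sup_x\P[x\text{ is active at level }k]\le\exp(-L_k^{0.3})$.
\end{lemma}

\begin{proof}
It suffices to prove the bound for $p_{k+1}$ assuming $p_k\le L_k^{-3d\gamma^2}$. This assumption holds for $k=0$ by \eqref{eq:bad}, and for later $k$ it follows from the asserted bound. If $x$ is active at level $k+1$, then it lies either in a cluster that is not isolated or in an active new tile.

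In the first case $Q_{L'}(x)$ contains more than $(L')^{1/3}$ sites that are active at level $k$. Since $(6L+1)^d\le(L')^{0.02}$, we can choose $m=\lceil(L')^{0.31}\rceil$ of them at mutual distances greater than $3L$. By (1), the corresponding events depend on disjoint sets of patches. So this case has probability at most $(|Q_{L'}|p_k)^m\le e^{-m}$.

For the second case, condition on the event $\mathcal E$ that a given set $X$ is an isolated cluster and that the level-$k$ tiles in $X[R]$ are given sets. Let $t_j=L+jL^3$ for $0\le j\le N=\lfloor(R-L)/L^3\rfloor$, and let $q_j=\ch(X[t_j]^\circ)$. By \eqref{eq:mono},
\[
 (L')^{1/3}\ge|X|\ge\ch(X)\ge q_0\ge\dots\ge q_N\ge\ch(X[R]^\circ).
\]
Apply Lemma~\ref{lem:discharge} with $t=t_j$. Its set $O$ avoids $(S^\circ)^{+s}$ for every level-$k$ tile $S$. By (2), the event $\mathcal E$ and the numbers $q_0,\dots,q_j$ are therefore determined by $\bar V$ and $V|_{O^c}$. Thus, given $\mathcal E$ and $q_0,\dots,q_j$ with $q_j\ge1$, we have $q_{j+1}<q_j$ with probability at least $1/L_0$. Since $N/L_0\ge(L')^{0.45}$, Chernoff's bound gives
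\[
 \P[X[R]\text{ is active}\mid\mathcal E]\le\P\bigl[\mathrm{Bin}(N,1/L_0)<(L')^{1/3}\bigr]\le\exp(-(L')^{1/3}).
\]
The events $\mathcal E$ for which $x\in X[R]$ are disjoint. Adding the two cases proves the lemma.
\end{proof}

Large tiles are too sparse to shorten distances by much. A \emph{$k$-chain} is a finite sequence of sites in which each move is either a \emph{step}, of length at most $s$, or a \emph{jump} within one tile of level $k$.

\begin{lemma}\label{lem:chain}
The endpoints of a $k$-chain with $j$ steps are at distance at most $2sj+L_k$.
\end{lemma}

\begin{proof}
We prove the bound $v_kj+L_k$, where $v_0=s$ and $v_{k+1}=v_k+80sL_{k+1}^{-0.1}\le2s$. It is clear for $k=0$.

Consider first a $(k+1)$-chain from $y$ with $j\le L'/(40s)$ steps. We show, by induction on the number of moves, that its displacement is at most $v_kj+(L')^{0.9}$. The inductive hypothesis and \eqref{eq:diam} confine the chain to $Q_{L'/8}(y)$. By isolation, the clusters whose new tiles meet this cube have at most $(L')^{1/3}$ sites in total. After erasing loops, each new tile is used for at most one jump, and by \eqref{eq:diam} these jumps have total length at most $3(L')^{5/6}$. They cut the chain into at most $(L')^{1/3}+1$ pieces, which are $k$-chains. The displacement is thus at most $v_kj+((L')^{1/3}+1)L+3(L')^{5/6}\le v_kj+(L')^{0.9}$.

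A general $(k+1)$-chain splits into at most $1+80sj/L'$ chains of this kind. Adding their displacements completes the induction.
\end{proof}

\subsection{Decay at a fixed energy}
Define
\[
 \pi_{x,r}(E)=\sup\bigl\{|\psi(x)|^2:\ (H-E)\psi=0\text{ on }Q_r(x),\ \|\psi\|_{Q_{r+1}(x)}\le1\bigr\}.
\]
This quantity depends only on $V$ in $Q_r(x)$.

\begin{proposition}\label{prop:fixed}
For every integer $r\ge\frac14s^{C_0d^2}\log^{10}(e+\lambda)$,
\[
 \P\bigl[\pi_{x,r}(E)>e^{-r/(10s)}\bigr]\le\exp(-r^{0.26}).
\]
\end{proposition}

\begin{proof}
Choose the scales so that $L_k=\lfloor r^{0.9}\rfloor$ for some $k\ge1$. By Lemma~\ref{lem:active}, outside an event of the stated probability no site of $Q_r(x)$ is active at level $k$. Let $S_0$ be the level-$k$ tile of $x$, and let $S_{j+1}$ be the union of the tiles that meet $S_j^{+s}$. By Lemma~\ref{lem:chain}, $S_j^{+s}\subset Q_r(x)$ for $j\le j_*=\lfloor r/(4s)\rfloor$.

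Take $\psi$ as in the definition of $\pi_{x,r}$, and put $F_j=-\Phi_{S_j}(\psi)$. The set $S_j^{+s}\setminus S_j$ meets no core. Hence \eqref{eq:mono} and \eqref{eq:bdry} give $F_0\ge0$, $F_{j_*}\le1$, and
\[
 F_{j+1}\ge F_j+\|\psi\|^2_{S_j^{+s}\setminus S_j}\ge2F_j\qquad(0\le j<j_*).
\]
In particular $\|\psi\|^2_{S_0^{+s}\setminus S_0}\le F_1\le2^{1-j_*}$. Starting from $x$, at most $L_k+1$ applications of \eqref{eq:cone} lead into $S_0^{+2}\setminus S_0$. Therefore $|\psi(x)|^2\le(4d+\lambda)^{2L_k+2}\,2^{1-j_*}\le e^{-r/(10s)}$.
\end{proof}

\subsection{All energies and the proof of the criterion}\label{ssec:energy}
We use the two-cube method of von Dreifus and Klein \cite{vDK89}, and count intervals of exceptional energies as in \cite{Chu12}.

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $|x-y|\ge s^{C_0d^2}\log^{10}(e+\lambda)$ and $r=\lfloor|x-y|/3\rfloor$. Put $\tau^2=2e^{-r/(10s)}$ and
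\[
 \mathcal S_x=\{E\in\bar I\cap\Sigma:\pi_{x,r}(E)\ge\tau^2\}.
\]
The map $Y=\one_{Q_r(x)}(H-E)$ from $\ell^2(Q_{r+1}(x))$ to $\ell^2(Q_r(x))$ is onto, since there are no finitely supported solutions. So $\pi_{x,r}(E)=1-\langle Y\delta_x,(YY^*)^{-1}Y\delta_x\rangle$. This is a ratio of polynomials in $E$ of degree at most $2|Q_r|$, with denominator positive on $\Sigma$. Hence $\mathcal S_x$ is compact and has at most $2|Q_r|+2$ components.

If $\mathcal S_x\cap\mathcal S_y$ is nonempty, its least element is the left endpoint of a component of one of the two sets. The two sets are independent, so Proposition~\ref{prop:fixed} gives
\begin{equation}\label{eq:two}
 \P[\mathcal S_x\cap\mathcal S_y\ne\varnothing]\le(4|Q_r|+4)\exp(-r^{0.26})\le\exp(-|x-y|^{1/4}).
\end{equation}

Suppose that the sets are disjoint. Let $(\psi_j)$ be an orthonormal eigenbasis of the restriction of $H$ to a large cube. Its eigenvalues $E_j$ lie in $\Sigma$. If $E_j\in I$, then $|\psi_j(z)|\le\tau\|\psi_j\|_{Q_{r+1}(z)}$ for $z=x$ or for $z=y$. By the Cauchy--Schwarz inequality,
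\[
 \sum_{E_j\in I}|\psi_j(x)\psi_j(y)|\le2\tau|Q_{r+1}|^{1/2}\le e^{-|x-y|/(100s)} .
\]
The restrictions converge strongly to $H$, so $\mathcal Q_I(x,y)$ obeys the same bound. This proves \eqref{eq:loc}. It follows that almost surely $\sum_y\mcQ_I(x,y)^2<\infty$ for every $x$, and the RAGE theorem gives pure point spectrum in $I$.

By \eqref{eq:two} and the Borel--Cantelli lemma, almost surely, for each $x$, the two sets are disjoint for all but finitely many $y$. Let $\psi$ be a normalized eigenfunction with eigenvalue $E\in I$, and choose $x$ with $\psi(x)\ne0$. For large $|y|$ we have $E\in\mathcal S_x$. Hence $E\notin\mathcal S_y$ and $|\psi(y)|\le\tau$, which is the required decay.

For the last assertion, take a $\frac12s^{-1/2}$-dense subset of $\bar I\cap\Sigma$ with at most $s$ points. By \eqref{eq:hyp}, outside an event of probability $s^{1-C_0d^4}$, Lemma~\ref{lem:agmon} applies at $x=0$ for every $E\in\bar I\cap\Sigma$. The finite-volume argument above then gives $\mcQ_I(0,y)\le\exp(-s^{1/3})|Q_s|^{1/2}$ for all $y$. Taking expectations finishes the proof.
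\end{proof}

\section{The effective bands}\label{sec:bands}

We now construct $\mcB$ and verify \eqref{eq:hyp} outside it. In this section and the next, $C$ denotes constants depending only on $\eps$. Except in Section~\ref{ssec:alld}, $d$ is large depending on $\eps$. Put
\[
 a=\eps d,\qquad n=\lfloor\eps^2d/2000\rfloor,\qquad\Lambda_j=\{x\in\Z^d:\|x\|_1\le j\},
\]
and choose $0<c\le\eps^2/40$, depending only on $\eps$, with $e^{cd}\le2^{n/5}$. We call $2d$ and $2d+\lambda$ the \emph{poles}.

Write $A=A_++A_+^*$, where $A_+$ moves away from the origin. A site has at most $2d$ outward neighbors, and a site of $\Lambda_{j+1}$ has at most $j+1$ inward neighbors. Schur's test gives
\begin{equation}\label{eq:ball}
 \|A\one_{\Lambda_j}\|\le2\sqrt{2d(j+1)}\le a/8\qquad\text{for }j\le2n .
\end{equation}

\subsection{The fiber operators}
Let $\mcH$ be the space of square-integrable functions of $V$, and let $(\tau_xV)_y=V_{x+y}$. For $\theta\in\R^d$ define operators on $\mcH$ by
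\[
 \mathsf A_\theta F=\sum_{\|x\|_1=1}e^{i\theta\cdot x}F\circ\tau_x,\qquad \sH_\theta=2d+\lambda V_0-\mathsf A_\theta .
\]
The map taking $F$ to the function $x\mapsto e^{i\theta\cdot x}F(\tau_xV)$ intertwines $\mathsf A_\theta$ with $A$, and multiplication by $V_0$ with multiplication by $V$. So for every noncommutative polynomial $p$,
\begin{equation}\label{eq:fiber}
 \sum_ye^{i\theta\cdot y}\,\E\langle\delta_0,p(A,V)\delta_y\rangle=\langle1,p(\mathsf A_\theta,V_0)1\rangle .
\end{equation}

Let $\mcH_j$ be the space of functions of $V|_{\Lambda_j}$, and $\sP_j$ the projection onto it, with $\sP_{-1}=0$. These projections commute with $V_0$. Put $\sX F=\mathsf A_\theta F-\alpha\E F$, where $\alpha=\alpha(\theta)$ is as in \eqref{eq:M}. Then $\sX1=0$ and $\sX\mcH_j\subset\mcH_{j+1}$.

The functions $\sigma_S=\prod_{x\in S}(2V_x-1)$, for finite $S$, form an orthonormal basis of $\mcH$. On the span of the translates of one nonempty $S$, indexed by the position of a marked point of $S$, the operator $\sX$ is a copy of $A$ with phases. Thus \eqref{eq:ball} gives
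\begin{equation}\label{eq:X}
 \|\sX\sP_j\|\le a/8\quad(j\le2n),\qquad\|\sX\sP_0\|=\sqrt{2d},\qquad\sP_0\sX\sP_0=0 .
\end{equation}
The operator $\sH_\theta+\sX$ acts on $\mcH_0$ as $M(\alpha)$, and its spectrum on $\mcH_0^\perp$ consists of the poles. Let $\sH^{(n)}_\theta$ be the compression of $\sH_\theta$ to the finite-dimensional space $\mcH_n$, and define
\begin{equation}\label{eq:B}
 \mcB=\mcN\cup\bigcup_{\theta\in\R^d}\spec\sH^{(n)}_\theta .
\end{equation}
Each ordered eigenvalue of $\sH^{(n)}_\theta$ is continuous and periodic in $\theta$. At $\theta^0=(\frac\pi2,\dots,\frac\pi2)$, where $\alpha=0$, it lies within $a/8$ of a pole. So $\mcB$ is compact and is a union of at most two intervals.

\begin{lemma}\label{lem:wave}
Let $\nu$ be an eigenvalue of $M(\alpha(\theta))$ at distance at least $a/2$ from the poles, with unit eigenvector $F_0\in\mcH_0$. Then $\sH^{(n)}_\theta$ has exactly one eigenvalue $\mu$ with $|\mu-\nu|<3a/8$. It has a unit eigenvector $F$ such that
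\[
 |\mu-\nu|\le C,\qquad\|F-F_0\|\le Cd^{-1/2},\qquad\|(\sH_\theta-\mu)F\|\le a3^{-n}.
\]
Moreover, $|\langle1,F_0\rangle|^2\ge\eps^2/16$.
\end{lemma}

\begin{proof}
A pole lies between the two eigenvalues of $M(\alpha)$. So $\nu$ is a simple eigenvalue of $\sH_\theta+\sX$, at distance at least $a/2$ from the rest of its spectrum. By \eqref{eq:X} and Weyl's inequality, $\mu$ exists, is unique, and satisfies $|\mu-\nu|\le a/8$. Since $\|(\sH^{(n)}_\theta-\nu)F_0\|\le\sqrt{2d}$, the part of $F_0$ orthogonal to $F$ has norm at most $Cd^{-1/2}$. This gives the second bound for a suitable phase of $F$. The first bound then follows from
\[
 |\mu-\nu|\,|\langle F_0,F\rangle|=|\langle\sX F_0,F\rangle|=|\langle\sX F_0,F-F_0\rangle|\le C .
\]
For $0\le j<n$, applying $1-\sP_j$ to the eigenvalue equation gives
\[
 (2d+\lambda V_0-\mu)(1-\sP_j)F=(1-\sP_j)\sP_n\sX(1-\sP_{j-1})F .
\]
As $\mu$ is at distance at least $3a/8$ from the poles, $\|(1-\sP_j)F\|\le\frac13\|(1-\sP_{j-1})F\|$. The third bound follows, because $(\sH_\theta-\mu)F=-(1-\sP_n)\sX(1-\sP_{n-1})F$.

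Finally, $F_0=\alpha\langle1,F_0\rangle(2d+\lambda V_0-\nu)^{-1}$. Taking norms gives $1\le(4d/a)|\langle1,F_0\rangle|$.
\end{proof}

By Weyl's inequality, every eigenvalue of $\sH^{(n)}_\theta$ outside $\mcN$ is within $a/8$ of some $\nu$ as in the lemma, so it is the corresponding $\mu$. Conversely, every point of $\mcB_\infty\setminus\mcN$ is such a $\nu$ for some $\theta$. Hence $\mcB$ is within Hausdorff distance $C$ of $\mcB_\infty\cup\mcN$.

\subsection{The initial-scale estimate}
We need two lemmas. The first says that a resolvent expansion started from a local vector barely sees the extreme part of the spectrum of the hopping operator.

\begin{lemma}\label{lem:trunc}
Let $\mathcal K_0\subset\mathcal K_1\subset\cdots$ be subspaces of a Hilbert space. Let $X$ be self-adjoint, with $\|X\|\le2d$, $X\mathcal K_j\subset\mathcal K_{j+1}$, and $\|Xu\|\le(a/8)\|u\|$ for $u\in\mathcal K_{2n}$. Let $W$ preserve each $\mathcal K_j$ and satisfy $\|W\|\le1/a$. Put $\Pi=\one[|X|>a/2]$ and $X'=X(1-\Pi)$. Then for each unit vector $u_0\in\mathcal K_0$, the vector $v=(1-WX')^{-1}u_0$ satisfies
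\[
 \Bigl\|v-\sum_{j=0}^n(WX)^ju_0\Bigr\|\le C4^{-n},\qquad\|\Pi v\|\le C4^{-n}.
\]
\end{lemma}

\begin{proof}
Let $u$ be the sum in the statement. Then $u\in\mathcal K_n$ and $\|u\|\le2$, so $\|\Pi u\|\le(2/a)^n\|X^nu\|\le2\cdot4^{-n}$. Also $(1-WX')u=u_0-(WX)^{n+1}u_0+WX\Pi u$. The last two terms have norm at most $C4^{-n}$, and $\|WX'\|\le1/2$. Both bounds follow.
\end{proof}

\begin{lemma}\label{lem:ES}
Let $Z$ be an $N\times N$ Hermitian matrix depending on finitely many $V_x$, and let $Z^x$ be its value after flipping $V_x$. If $\|\sum_x(Z-Z^x)^2\|\le\sigma^2$ for every configuration, then for each integer $p\ge1$,
\[
 \P\bigl[\|Z-\E Z\|>e\sigma\sqrt p\,\bigr]\le Ne^{-2p}.
\]
\end{lemma}

\begin{proof}
The matrix Efron--Stein inequality of Paulin, Mackey and Tropp \cite[Theorem 4.2]{PMT16} states that $\E\tr(Z-\E Z)^{2p}\le(2(2p-1))^p\,\E\tr\mathbf V^p$. Here $\mathbf V=\frac12\sum_x\E[(Z-Z^{(x)})^2\mid V]$, and $Z^{(x)}$ is obtained by resampling $V_x$. In our case $\mathbf V=\frac14\sum_x(Z-Z^x)^2$, so the right side is at most $N(p\sigma^2)^p$. Now apply Markov's inequality.
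\end{proof}

\begin{proposition}\label{prop:initial}
Let $2^{-n}\le\eta\le1$, $\dist(E,\mcB)\ge\eta$ and $s\ge d$. With probability at least $1-(2s+3)^d\exp(-2d^8)$, every $f$ supported in $Q_s$ satisfies $\|f\|\le(C/\eta)\|(H-E)f\|$.
\end{proposition}

\begin{proof}
We may replace $\Z^d$ by the torus of side $2s+3$, since this does not change $(H-E)f$. Let $A$ now be the adjacency operator of the torus, and put
\[
 \Pi=\one[|A|>a/2],\qquad A'=A(1-\Pi),\qquad D=2d+\lambda V-E,\qquad W=D^{-1}.
\]
As $E\notin\mcN$, we have $\|W\|\le1/a$. So $G=(D-A')^{-1}=(1-WA')^{-1}W$ exists for every $V$, and $\|G\|\le2/a$. Let $Z=\Pi G\Pi$. If $(H-E)f=h$, then
\begin{equation}\label{eq:BS}
 f=Gh+GA\Pi f,\qquad(1-ZA)\Pi f=\Pi Gh .
\end{equation}
It therefore suffices to prove $\|(1-ZA)^{-1}\|\le6d/\eta$ on the range of $\Pi$.

\smallskip
\noindent\textbf{Step 1: fluctuations.}
Let $v_x=(1-WA')^{-1}\delta_x$. Lemma~\ref{lem:trunc}, with $X=A$ and $\mathcal K_j=\ell^2(x+\Lambda_j)$, gives $\|\Pi v_x\|\le C4^{-n}$ for every configuration. Let a superscript $x$ denote a flip at $x$. The resolvent identity and $G\delta_x=W_xv_x$ give
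\[
 Z-Z^x=(W_x-W_x^x)\,(\Pi v_x)(\Pi v_x^x)^* .
\]
This matrix is Hermitian, so its square is at most $Ca^{-2}16^{-n}\,\Pi v_xv_x^*\Pi$. Moreover $\|\sum_xv_xv_x^*\|=\|(1-WA')^{-1}\|^2\le4$. By Lemma~\ref{lem:ES} with $p=d^8$, with the stated probability
\begin{equation}\label{eq:fluct}
 \|Z-\E Z\|\le Cd^44^{-n}/a .
\end{equation}

\smallskip
\noindent\textbf{Step 2: the mean.}
The operator $\E G$ is translation invariant. Let $g(\theta)$ be its eigenvalue on the plane wave $e^{i\theta\cdot x}$. Such a wave lies in the range of $\Pi$ exactly when $|\alpha(\theta)|>a/2$, and we fix one with this property.

Define the fiber operators on the torus in the same way as on $\Z^d$. On $\mcH_{2n}$ they act exactly as before. All spaces are now finite-dimensional, so \eqref{eq:fiber} extends to $G$. Since $|\alpha|>a/2$, we have $\mathsf A_\theta\one[|\mathsf A_\theta|\le a/2]=\sX\one[|\sX|\le a/2]=:\sX'$. With $W_0=(2d+\lambda V_0-E)^{-1}$, this gives
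\[
 g(\theta)=\langle1,(1-W_0\sX')^{-1}W_0\rangle .
\]
Let $m=\langle1,(1-W_0\sP_n\sX\sP_n)^{-1}W_0\rangle$. Both numbers are within $C4^{-n}/a$ of $\sum_{j\le n}\langle1,(W_0\sX)^jW_0\rangle$. For $g(\theta)$ this is Lemma~\ref{lem:trunc} with $\mathcal K_j=\mcH_j$, and for $m$ it follows from the Neumann series and \eqref{eq:X}.

On $\mcH_n$, the operator $\sH^{(n)}_\theta-E$ is the rank-one perturbation of $W_0^{-1}-\sP_n\sX\sP_n$ by $-\alpha\langle1,\cdot\rangle1$. Therefore
\[
 (1-\alpha m)\bigl(1+\alpha\langle1,(\sH^{(n)}_\theta-E)^{-1}1\rangle\bigr)=1 .
\]
By \eqref{eq:B}, the second factor has modulus at most $1+2d/\eta$. Hence $|1-\alpha g(\theta)|\ge\eta/(3d)-C4^{-n}$.

On the range of $\Pi$, the operator $1-(\E Z)A$ is diagonal in the plane waves, with entries $1-\alpha g(\theta)$. By \eqref{eq:fluct}, $1-ZA$ is bounded below there by $\eta/(3d)-Cd^44^{-n}\ge\eta/(6d)$, as required.
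\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We have $\|(\sH^{(n)}_\theta-2d+\alpha)1\|\le\lambda$ for every $\theta$, so every point of $\Sigma$ is within $2\lambda$ of $\mcB$. If $\lambda<\eta/2$, then $I\cap\Sigma$ is empty and there is nothing to prove.

Otherwise take $s=\lceil(d/\eta)^{2C_0}\rceil$. Then $s\ge(2d/\min(1,\lambda))^{C_0}$, $s^{-1/2}\le\eta/d$, and $\log s\le Cd$. So Proposition~\ref{prop:initial} implies \eqref{eq:hyp}, and Theorem~\ref{thm:crit} gives localization with length $100s$.

If $\lambda\le e^d$, then \eqref{eq:loc} holds for $|y|\ge r_*:=s^{C_0d^2+1}$. Using the last assertion of Theorem~\ref{thm:crit} for the other $y$, we get
\[
 \sum_y\E\mcQ_I(0,y)\le(3r_*)^ds^{-C_0d^4/2}+\sum_{|y|\ge r_*}2\exp(-|y|^{1/4})\le e^{-d}.\qedhere
\]
\end{proof}

\subsection{Every dimension}\label{ssec:alld}
Here we separate low and high momenta, an idea used at weak disorder by Klopp \cite{Klo02}.

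\begin{proof}[Proof of Theorem~\ref{thm:alld}]
Let $c=c(\eps)\le1/2$ be a small constant, unrelated to the one above. Put
\[
 \lambda'=\min(\lambda,cd),\qquad y=d/\lambda'\ge1/c,\qquad u=8\lambda'/\eps,\qquad s=\lceil(2dy/\eps)^{C_0}\rceil .
\]
Then $s\ge(2d/\min(1,\lambda))^{C_0}$. Let $\Pi$ be the spectral projection onto $[0,u]$ of the Dirichlet restriction of $-\Delta$ to $Q_s$. The Dirichlet heat kernel is at most the free one, and $e^{t\Delta}(x,x)\le t^{-d/2}$. Taking $t=d/u$ gives
\[
 \Pi(x,x)\le e^{tu}t^{-d/2}=\bigl(8e^2/(\eps y)\bigr)^{d/2}=:\sigma^2 .
\]
The matrix $Z=\Pi V\Pi$ satisfies $\sum_x(Z-Z^x)^2\le\sigma^2$. Let $p=\lceil C_0d^4\log s\rceil\le Cd^5\log y$. As $y\to\infty$, $\sigma^2p\to0$ uniformly in $d$. So for small $c$, Lemma~\ref{lem:ES} shows that $\Pi V\Pi\ge\frac12(1-\frac\eps4)\Pi$ outside an event of probability $|Q_s|e^{-2p}\le s^{-C_0d^4}$.

Assume this bound, let $f$ be supported in $Q_s$, and write $f_1=\Pi f$, $f_2=f-f_1$. Then
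\[
 \langle f,Hf\rangle\ge u\|f_2\|^2+\lambda'\Bigl(\bigl(1-\tfrac\eps4\bigr)\|Vf_1\|^2-\tfrac4\eps\|f_2\|^2\Bigr)\ge\frac{\lambda'}2\Bigl(1-\frac\eps2\Bigr)\|f\|^2 .
\]
For $E\le(1-\eps)\lambda'/2$ this gives $\|(H-E)f\|\ge\frac14\eps\lambda'\|f\|\ge s^{-1/2}\|f\|$. Thus \eqref{eq:hyp} holds, and Theorem~\ref{thm:crit} applies.
\end{proof}

\section{Long-range correlations inside the bands}\label{sec:inside}

Inside $\mcB\setminus\mcN$, the spectral measure of $\sH_\theta$ has a very narrow peak that moves with $\theta$. We show that this is incompatible with short-range correlations. The notation is that of Section~\ref{sec:bands}, with $c$ as chosen at its start.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By shrinking $J$, we may assume that its length is $2^{-n/4}$.

\smallskip
\noindent\textbf{Step 1: an oscillating test function.}
By \eqref{eq:B}, the midpoint of $J$ is the value of an ordered eigenvalue $\mu(\theta)$ of $\sH^{(n)}_\theta$ at some $\theta^*$. By periodicity we may assume $|\theta^*-\theta^0|\le\pi$. Since $\mu(\theta^0)\in\mcN$, the values of $\mu$ on the segment from $\theta^*$ to $\theta^0$ cover one open half $J'$ of $J$.

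Choose a real $f\in C_c(J')$ with $|f|\le1$ and Lipschitz constant at most $2^{n/2}$, which takes the values $1$ and $-1$ alternately at $m\ge2^{n/4}/10$ points. Taking the first times at which $\mu$ reaches these points, we obtain $\theta^1,\dots,\theta^m$, in order along the segment, at which $f(\mu(\theta^j))$ alternates between $1$ and $-1$. Define
\[
 g(\theta)=\langle1,f(\sH_\theta)1\rangle .
\]
This is a real continuous function with $|g|\le1$. By \eqref{eq:fiber} and polynomial approximation, its Fourier coefficients are $\E\langle\delta_0,f(H)\delta_y\rangle$, which have modulus at most $\E\mcQ_J(0,y)$.

\smallskip
\noindent\textbf{Step 2: the function $g$ oscillates.}
Fix $\theta=\theta^j$. As $\mu=\mu(\theta)\notin\mcN$, Lemma~\ref{lem:wave} applies. Let $\nu,F_0,F$ be as there. The spectral theorem gives
\[
 \|f(\sH_\theta)F-f(\mu)F\|\le2^{n/2}a3^{-n},\qquad\text{hence}\qquad\|f(\sH_\theta)F_0-f(\mu)F_0\|\le Cd^{-1/2}.
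\]
Let $F_1$ be the other unit eigenvector of $M(\alpha)$, with eigenvalue $\nu_1$. Then $\dist(\nu_1,J)\ge a/4$, and $\|(\sH_\theta-\nu_1)F_1\|\le\sqrt{2d}$ by \eqref{eq:X}. So $\|f(\sH_\theta)F_1\|\le Cd^{-1/2}$. Expanding $1$ in the basis $F_0,F_1$ of $\mcH_0$, we find
\[
 \bigl|g(\theta)-|\langle1,F_0\rangle|^2f(\mu)\bigr|\le Cd^{-1/2}.
\]
Thus the numbers $g(\theta^j)$ alternate in sign and have modulus at least $\eps^2/20$.

\smallskip
\noindent\textbf{Step 3: Bernstein's inequality.}
Let $r=2^{n/5}\ge e^{cd}$, and suppose that $\sum_{|y|>r}\E\mcQ_J(0,y)<\eps^2/40$. Let $g_r$ be the part of the Fourier series of $g$ with $|y|\le r$. Then $|g-g_r|<\eps^2/40$ everywhere. So the variation of $g_r$ along the segment is at least $(m-1)\eps^2/20$.

On the other hand, $|g_r|\le2$, and $g_r$ has degree at most $r$ in each variable. By Bernstein's inequality its partial derivatives are at most $2r$ in modulus, so this variation is at most $2\pi dr$. As $m\ge2^{n/4}/10$, this is a contradiction for large $d$.
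\end{proof}

\end{document}
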